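# The Brown–Shields conjecture is true when $\log|f|\in L^{1+\varepsilon}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Brown–Shields conjecture on cyclic vectors in the Dirichlet space was recently disproved. We show that it fails only at an endpoint. Every nonzero Dirichlet function satisfies $\log|f|\in L^1(\mathbb T)$. We prove that if $\log|f|\in L^p(\mathbb T)$ for some $p>1$, then the invariant subspace generated by $f$ is determined by its inner factor and its boundary zero set. In particular the conjecture holds for $f$. No weaker Orlicz condition suffices. We also give a real-variable characterization of all cyclic vectors in every superharmonically weighted Dirichlet space, and we disprove the conjecture in each $\mathcal D_\alpha$, $0<\alpha<1$.

## 1. Introduction

For a positive superharmonic function $\omega$ on the unit disc $\mathbb D$, let $\mathcal D_\omega$ be the space of $f\in H^2$ with
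$$D_\omega(f)=\frac1\pi\int_{\mathbb D}|f'|^2\omega\,dx\,dy<\infty .$$
The weight $\omega=1$ gives the Dirichlet space $\mathcal D$, and $\omega=(1-|z|^2)^\alpha$ gives $\mathcal D_\alpha$. Write $[f]$ for the closure of the polynomial multiples of $f$. The function $f$ is *cyclic* if $[f]$ is the whole space. Put
$$Z(f)=\{\zeta\in\mathbb T:\lim_{r\to1}f(r\zeta)=0\},\qquad \underline Z(f)=\{\zeta\in\mathbb T:\liminf_{z\to\zeta}|f(z)|=0\}.$$
A set is *polar* if it has logarithmic capacity zero, and "q.e." means outside a polar set. Let $\mathcal D_E=\{g\in\mathcal D:g=0\text{ q.e. on }E\}$.

In 1984 Brown and Shields [BS, Questions 11, 12] asked whether $[f]$ has the form $\mathcal D_E$ for every outer $f\in\mathcal D$, and whether every outer $f$ with polar $Z(f)$ is cyclic. The second question became the Brown–Shields conjecture.

### Previous results

An outer $f\in\mathcal D$ is known to be cyclic when $E=\underline Z(f)$ satisfies any of the following, where $E_t$ is the $t$-neighbourhood of $E$:

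* $E$ is countable (Hedenmalm–Shields [HS], Richter–Sundberg [RS2]);
* the capacity of $E_t$ tends to zero fast enough (El-Fallah–Kellay–Ransford [EKR1]);
* $|E_t|=O(t^\gamma)$ for some $\gamma>0$ and $\int_0dt/|E_t|=\infty$ [EKR2].

Each of these conditions is stronger than polarity. Sufficient conditions involving iterated logarithms of $f$ are given in [APRS]. Weighted results for Cantor sets and porous sets appear in [EKR3, EKM]. Bahajji-El Idrissi, El-Fallah, Elmadani and Hanine [BEEH] developed the theory for all superharmonic weights and stated the conjecture in that generality.

In November 2026, Chen, Fang and Guo [CFG] answered both questions of Brown and Shields negatively. Malman [Ma] then gave Hölder continuous counterexamples. This leaves the problem of finding when the conjecture is true, and what replaces it in general.

### New results

Let $\Sigma(f)$ be the set of points of $\mathbb T$ that have no neighbourhood $I$ with $\log|f|\in\bigcup_{p>1}L^p(I)$. It is a closed subset of $\underline Z(f)$. Call a closed set $E\subset\mathbb T$ a *strong Carleson set* if $\log\operatorname{dist}(\cdot,E)\in L^p(\mathbb T)$ for some $p>1$.

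**Theorem A.** *Let $0\ne f\in\mathcal D$ have inner factor $\Theta$. Suppose that $\log|f|\in L^p(\mathbb T)$ for some $p>1$ or, more generally, that $\Sigma(f)$ is covered by countably many strong Carleson sets. Then*
$$[f]=\Theta H^2\cap\mathcal D_{Z(f)}.$$
*In particular, $f$ is cyclic if and only if $f$ is outer and $Z(f)$ is polar. Moreover, every closed invariant subspace containing such a function has the form $\Theta'H^2\cap\mathcal D_E$ with $\Theta'$ inner.*

No continuity of $f$, regularity of $Z(f)$ or rate of decay of capacities is assumed. Closed sets of upper box dimension less than $1$ are strong Carleson sets. So the theorem applies whenever $\underline Z(f)$ has packing dimension less than $1$, and it contains the first and third results listed above.

The integrability hypothesis is optimal.

**Theorem B.** *Let $\Psi$ be convex and increasing on $[0,\infty)$, with $\Psi(0)=0$. The following are equivalent.*

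1. *Every outer $f\in\mathcal D$ with polar $Z(f)$ and $\Psi(\log^+\frac1{|f|})\in L^1(\mathbb T)$ is cyclic.*
2. $\liminf_{t\to\infty}\log\Psi(t)/\log t>1$.

Thus, for example, the conjecture fails in every class $L(\log L)^k$.

The main tool is an analogue for $\mathcal D$ of the Beurling–Malliavin multiplier theorem. Let $P$ denote the Poisson integral. Extend $D_\omega$ to $\psi\in L^2(\mathbb T)$ by
$$D_\omega(\psi)=\frac1{2\pi}\int_{\mathbb D}|\nabla P\psi|^2\omega\,dx\,dy,$$
and write $D$ when $\omega=1$.

**Theorem C.** *Let $1<p<\infty$ and $p'=p/(p-1)$. Suppose $0<\phi\le1$ a.e. on $\mathbb T$, $D(\phi)<\infty$ and $\log\phi\in L^p$. Put $T=1+\|\log\phi\|_p$. Then there is an outer $g\in\mathcal D$ with*
$$|g|\le\phi\ \text{ a.e.},\qquad D(g)\le C(p')^2\,T\,D(\phi),\qquad |g(0)|\ge e^{-CT},$$
*where $C$ is absolute.*

The next theorem needs no integrability hypothesis. For $0<\psi\le1$ a.e., define the Muckenhoupt-type quantity
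$$K(\psi)=\sup_{z\in\mathbb D}\ \big(P\psi(z)\big)^2\,P\big[\log\tfrac1\psi\big](z).$$

**Theorem D.** *Let $\omega$ be positive and superharmonic. An outer $f\in\mathcal D_\omega$ is cyclic if and only if there are functions $\psi_n$ on $\mathbb T$ and constants $C_n$ such that*
$$0<\psi_n\le\min(1,C_n|f|),\quad \psi_n\to1\text{ in measure},\quad \sup_nD_\omega(\psi_n)<\infty,\quad \sup_nK(\psi_n)<\infty .$$

In $\mathcal D$, polarity of $Z(f)$ provides the first three properties (see §6). The fourth is what the conjecture missed.

A closed set $E$ is *porous* if, for some $c>0$, every arc $I$ contains a point at distance at least $c|I|$ from $E$. As in [BEEH], $c_\omega(E)=0$ means that there are $e_n$ with $|e_n|\ge1$ a.e. near $E$ and $\|e_n\|_2^2+D_\omega(e_n)\to0$.

**Theorem E.** *(a) Let $\omega$ be positive and superharmonic. If $f\in\mathcal D_\omega$ is outer, $\underline Z(f)$ is porous and $c_\omega(\underline Z(f))=0$, then $f$ is cyclic.*

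*(b) Let $0<\alpha<1$ and $0<\gamma<1-\alpha$. There is an outer $f\in\mathcal D$, continuous on $\overline{\mathbb D}$, that is not cyclic in $\mathcal D_\alpha$, although $1/f\in H^s$ for some $s>0$ and the zero set $E$ of $f$ satisfies*
$$|E_t|=O(t^\gamma),\qquad \int_0\frac{dt}{t^\alpha|E_t|}=\infty .$$

Divergence of this integral implies that $E$ has zero capacity for $\mathcal D_\alpha$, and that $E$ is polar when $\alpha=0$ [Ca, §IV]. So the conjecture fails in every $\mathcal D_\alpha$, and Theorem A does not extend to these spaces. Part (b) also shows that [BEEH, Theorem 6.6], which asserts cyclicity under the two displayed conditions, is incorrect as stated. By (a), it is correct for porous sets.

## 2. Conventions and quoted results

We write $|A|$ for normalized Lebesgue measure on $\mathbb T$ and $\langle u\rangle_A$ for the mean of $u$ over $A$. The uncentred maximal operator over open arcs (including $\mathbb T$) is $M$. The arc $RI$ is concentric with $I$ and $R$ times as long, or is $\mathbb T$ if $R|I|>1$. The outer function with modulus $\psi$, positive at $0$, is $O(\psi)$. For outer $f,g$, put $f\vee g=O(\max(|f|,|g|))$ and $f\wedge g=O(\min(|f|,|g|))$.

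We use the following results of Richter, Sundberg and Aleman; see [RS1], [Al] and [BEEH, §§2, 5].

* **(F1)** Polynomials are dense in $\mathcal D_\omega$. If $f,g\in\mathcal D_\omega$ and $|g|\le C|f|$ in $\mathbb D$, then $g\in[f]$.
* **(F2)** For outer $f\in\mathcal D_\omega$ we have $D_\omega(f\wedge1)\le D_\omega(f)$ and $[f\wedge1]=[f]$. If $f$ is also bounded, then $[f^2]=[f]$.
* **(F3)** In $\mathcal D$, every closed invariant subspace is singly generated. If it contains outer functions $f$ and $g$, it contains $f\vee g$. If $\Theta$ is inner, $F$ is outer and $\Theta F\in\mathcal D$, then $[\Theta F]=\Theta H^2\cap[F]$. The space $[F]$ contains the outer factors of its nonzero members.

A bounded, pointwise convergent sequence in $\mathcal D_\omega$ converges weakly, so $[f]$ is closed under such limits.

We also use standard potential theory [EKMR, FOT]. The capacity of an open set $G\subset\mathbb T$ is the infimum of $\|e\|_2^2+D(e)$ over $e\ge0$ with $e\ge1$ a.e. on $G$. Polar sets are those contained in open sets of arbitrarily small capacity. A function with $D(\psi)<\infty$ has a quasi-continuous representative, which we always use. For $f\in\mathcal D$ it is the radial limit. Inequalities between such functions that hold a.e. hold q.e. Each $\mathcal D_E$ is closed and invariant.

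Finally, let $\sigma_z$ be harmonic measure at $z$, and put
$$\operatorname{Var}_z\psi=P[|\psi|^2](z)-|P\psi(z)|^2=\tfrac12\iint|\psi(\zeta)-\psi(\xi)|^2\,d\sigma_z(\zeta)\,d\sigma_z(\xi).$$
By the Littlewood–Paley formula, this is a constant times the Green potential of $|\nabla P\psi|^2$. Every $\omega$ is an increasing limit of Green potentials. Hence, by Fubini's theorem, *a linear inequality between variances that holds for all $z$ implies the same inequality for $D_\omega$.* In particular:

* composition with a contraction, and passage to the outer factor, do not increase $D_\omega$;
* $D_\omega(\max(\phi,\psi))$ and $D_\omega(\min(\phi,\psi))$ are at most $D_\omega(\phi)+D_\omega(\psi)$;
* $D_\omega$ is bounded on the set of $1$-Lipschitz functions.

## 3. Passing between real and analytic functions

**Lemma 1.** *Let $0<\psi\le1$, $K=K(\psi)<\infty$ and $g=O(\psi^2)$. Then*
$$\operatorname{Var}_zg\le(14+64K)\operatorname{Var}_z\psi\qquad(z\in\mathbb D).$$
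*Consequently $D_\omega(g)\le(14+64K)D_\omega(\psi)$.*

*Proof.* Fix $z$ and let $a=P\psi(z)$. As in [BEEH, Theorem 2.2], the inequality $e^x\ge1+x$ gives
$$\operatorname{Var}_zg\le P[B(\psi)](z),\qquad B(t)=t^4-a^4-4a^4\log(t/a).$$
We have $B(a)=B'(a)=0$ and $B''\le28$ on $[a/2,1]$. For $t<a/2$ we have $B(t)\le4a^4\log(1/t)$. Therefore $\operatorname{Var}_zg\le14q(z)+4a^4y(z)$, where
$$q=P[(\psi-a)^2],\qquad y=P\big[1_{\{\psi<a/2\}}\log\tfrac1\psi\big].$$
Since $q(z)=\operatorname{Var}_z\psi$, it suffices to show that $y(z)\le16Ka^{-4}q(z)$.

Where $P\psi\ge a/2$ we have $y\le4K/a^2$. Where $P\psi=a/2$ we have $q\ge a^2/4$. Define $s=(y-16Ka^{-4}q)_+$ on $\{P\psi>a/2\}$, and $s=0$ elsewhere in $\mathbb D$. By these two bounds, $s$ is bounded, continuous and subharmonic.

At almost every point with $\psi<a/2$, the radius eventually leaves $\{P\psi>a/2\}$. At almost every other point, $y\to0$ radially. So $s$ has radial limit zero a.e., and hence $s(z)=0$. ∎

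The next lemma goes in the other direction. Division by $1+\log(1/h)$ is in the spirit of [APRS].

**Lemma 2.** *Let $h\in\mathcal D_\omega$ be outer, with $|h|\le1$ and $h(0)>0$. Put $V=-\log h$ and $\eta_h=|h/(1+V)|^2$ on $\mathbb T$. Then*
$$\eta_h\le|h|,\qquad K(\eta_h)\le4,\qquad D_\omega(\eta_h)\le16D_\omega(h),\qquad [O(\eta_h^2)]=[h].$$
*Moreover, $\log\eta_h-2\log|h|\in L^q$ for every $q<\infty$.*

*Proof.* We have $\operatorname{Re}V\ge0$, so $\eta_h\le|h|$. For $0<\varepsilon\le1$ put $h_\varepsilon=h/(1+\varepsilon V)$. Then $|h_\varepsilon'|\le2|h'|$, which gives the energy bound. Also $|h_\varepsilon|\le|h_1|/\varepsilon$, so $h_\varepsilon\in[h_1]$. Letting $\varepsilon\to0$ gives $h\in[h_1]$. Thus $[h]=[h_1]=[h_1^4]=[O(\eta_h^2)]$.

Since $\eta_h\le\operatorname{Re}\frac1{1+V}$, we have $P\eta_h\le1/|1+V|$ in $\mathbb D$. Since $1+V$ is outer,
$$P[\log(1/\eta_h)]=2\operatorname{Re}V+2\log|1+V|\le4|1+V|.$$
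Hence $K(\eta_h)\le4$. Finally, $\log(1+V)$ has bounded imaginary part, so it lies in every $H^q$. ∎

**Proof of Theorem D.** Suppose the $\psi_n$ exist. By Lemma 1, the functions $g_n=O(\psi_n^2)$ are bounded in $\mathcal D_\omega$, and $\operatorname{Var}_0g_n\to0$. Thus $g_n(0)\to1$. As $|g_n|\le1$, it follows that $g_n\to1$ weakly. By (F1), $g_n\in[f]$, so $f$ is cyclic.

Conversely, suppose $p_nf\to1$ for polynomials $p_n$. The functions $h_n=O(\min(1,|p_nf|))$ satisfy
$$|h_n|\le\min(1,C_n|f|),\qquad \sup_nD_\omega(h_n)<\infty,\qquad h_n(0)\to1. \tag{1}$$
The last assertion holds because $\int\log^-|p_nf|\le\int\log^+|p_nf|-\log|p_n(0)f(0)|\to0$. Take $\psi_n=\eta_{h_n}$. Then
$$1\ge\int\psi_n\ge h_n(0)^2/(1-\log h_n(0))^2\to1,$$
and Lemma 2 gives the remaining properties. ∎

We will bound $K$ by means of the following lemma.

**Lemma 3.** *Let $0\le w\in L^1(\mathbb T)$.*

*(a) If $0\le\psi\le1$ and $\psi\,Mw\le A$ a.e., then $(P\psi)^2Pw\le CA$.*

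*(b) If $\lambda:\mathbb T\to[0,1]$ is $1$-Lipschitz and $w\le\log(1/\lambda)$, then $(P\lambda)^2Pw\le C(1+\|w\|_1)$.*

*Proof.* (a) Let $I_j$ be the arc with centre $z/|z|$ and length $2^j(1-|z|)$. Then $Pw(z)\le C\sum_{j\ge0}2^{-j}\langle w\rangle_{I_j}$. Enlarging these arcs to contain a given $\zeta\in\mathbb T$ gives
$$Pw(z)\le C\frac{|\zeta-z|}{1-|z|}Mw(\zeta).$$
Using $\psi\le\psi^{1/2}$, we obtain
$$P\psi(z)\le C\Big(\frac A{Pw(z)}\Big)^{1/2}\int_{\mathbb T}\frac{(1-|z|)^{1/2}}{|\zeta-z|^{3/2}}\,|d\zeta|\le C\Big(\frac A{Pw(z)}\Big)^{1/2}.$$

(b) On an arc $I\ni\zeta$ with $|I|\le\lambda(\zeta)/4\pi$, we have $w\le\log(2/\lambda(\zeta))$. On longer arcs, $\langle w\rangle_I\le4\pi\|w\|_1/\lambda(\zeta)$. Now apply (a). ∎

Directly from the definition,
$$K(\min(\phi,\psi))\le K(\phi)+K(\psi),\qquad K(\max(\phi,\psi))\le2K(\phi)+2K(\psi). \tag{2}$$
In the same way, Lemma 3(b) gives, for every $1$-Lipschitz $\lambda:\mathbb T\to[0,1]$,
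$$K(\max(\phi,\lambda))\le2K(\phi)+C(1+\|\log\phi\|_1). \tag{3}$$

## 4. Enlarging a zero set

In §§4–6 we take $\omega=1$. This section contains the one step that depends on the logarithmic kernel. It is a localized form of an idea of Bishop [Bi]: replacing arcs of length $\ell$ by arcs of length $\ell^\beta$ increases capacity by a bounded factor.

**Lemma 4.** *Let $B_r\subset B_\rho$ be concentric planar discs centred on $\mathbb T$, with radii satisfying $\rho\ge8r$. Let $\chi\ge0$ be superharmonic in $B_\rho$, and let $A\subset\mathbb T\cap B_r$ have positive measure. Then*
$$\langle\chi\rangle_A\le C\,\frac{\log(\rho/|A|)}{\log(\rho/r)}\,\chi(y)\qquad(y\in B_r).$$

*Proof.* The quotient of logarithms is at least $1$. By the Riesz decomposition and Harnack's inequality, it suffices to treat the Green function $\chi=G(\cdot,w)$ of $B_\rho$ with $w\in B_{2r}$. Taking the common centre as origin,
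$$G(x,w)=\log\frac{|\rho^2-\bar wx|}{\rho|x-w|}.$$
For $x,y\in B_r$ this gives
$$G(y,w)\ge\log\frac\rho{4r}\ge\frac13\log\frac\rho r,\qquad G(x,w)\le\log\frac{2\rho}{|x-w|}.$$
Since $|\{x\in\mathbb T:|x-w|<t\}|\le Ct$, the mean of the last function over $A$ is at most $\log(C\rho/|A|)$. ∎

**Lemma 5.** *Let $A,U\subset\mathbb T$ be measurable and let $\kappa\ge1$. Let $\mathcal J$ be a family of open arcs. Suppose that each $J\in\mathcal J$ has a number $R_J\in[16,1/|J|]$ with*
$$R_JJ\subset U,\qquad |A\cap J|\ge R_J^{-\kappa}|J|.$$
*If $\phi\ge0$, $D(\phi)<\infty$ and $\phi=0$ a.e. on $A$, then there is $\psi$ with $D(\psi)\le C\kappa^2D(\phi)$ such that, almost everywhere,*
$$0\le\psi\le\phi,\qquad \psi=\phi\text{ off }U,\qquad \psi=0\text{ on }\textstyle\bigcup\mathcal J .$$

*Proof.* Let $B_J$ be the planar disc centred at the midpoint of $J$ whose intersection with $\mathbb T$ is $R_JJ$. Its radius is between $2R_J/\pi$ and $R_J$ times that of the corresponding disc for $J$. Put $\Omega=\bigcup B_J$, a bounded open set with $\Omega\cap\mathbb T\subset U$.

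Extend $\phi$ to $\tilde\phi\ge0$ on $\mathbb C$, by $P\phi$ in $\mathbb D$ and by reflection outside. Then $\|\nabla\tilde\phi\|_2^2=4\pi D(\phi)$. Let $H$ minimize the Dirichlet integral in $\tilde\phi+W_0^{1,2}(\Omega)$. It is nonnegative, and harmonic in $\Omega$. Both $\|\nabla H\|_2$ and $\|\nabla(H-\tilde\phi)\|_2$ are at most $\|\nabla\tilde\phi\|_2$.

Next let $\chi$ minimize the Dirichlet integral in
$$\{\chi\in W_0^{1,2}(\Omega):\chi\ge(H-\tilde\phi)_+\}.$$
Then $\|\nabla\chi\|_2\le\|\nabla\tilde\phi\|_2$. Adding a nonnegative test function preserves the constraint, so $\chi$ has a superharmonic representative in $\Omega$. This representative is everywhere the limit of its disc averages, so it equals the Sobolev trace a.e. on $\mathbb T\cap\Omega$. In particular, $\chi\ge H$ a.e. on $A\cap\Omega$.

For $y\in J\in\mathcal J$, Harnack's inequality and Lemma 4 in $B_J$ give
$$H(y)\le9\langle H\rangle_{A\cap J}\le9\langle\chi\rangle_{A\cap J}\le C_0\kappa\,\chi(y),$$
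where $C_0\ge1$ is absolute. Let $\psi$ be the trace of $(H-C_0\kappa\chi)_+$ on $\mathbb T$. It vanishes on each $J$. It is at most $\phi$, because $H-\chi\le\tilde\phi$. It equals $\phi$ a.e. on $\mathbb T\setminus\Omega$, because elements of $W^{1,2}_0(\Omega)$ have zero trace there. Dirichlet's principle gives the energy bound. ∎

## 5. The multiplier theorem

We now make a function small wherever the maximal function of its logarithm is large. To do this we use maximal functions with a strictly decreasing sequence of exponents in $(1,p]$. The gap between consecutive exponents supplies the hypothesis of Lemma 5.

**Proposition 6.** *Let $0<\phi\le\eta\le1$, with $D(\phi)$, $D(\eta)$ and $K(\eta)$ finite. Put $u=\log(\eta/\phi)$. Suppose that $1<p<\infty$ and $\max(1,\|u\|_p)\le T<\infty$. Then there are functions $\psi$ and $N\ge0$ with*
$$\tfrac13\,16^{-N}\phi\le\psi\le\phi,\qquad \|N\|_1\le C(\|u\|_p/T)^p,$$
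$$D(\psi)\le C(p')^2\big(D(\phi)+D(\eta)\big),\qquad K(\psi)\le K(\eta)+CT .$$

*Proof.* For $k\ge0$ put
$$q_k=1+(p-1)2^{-k},\qquad T_k=16^kT,\qquad U_k=\{M(u^{q_k})>T_k^{q_k}\}.$$
By Hölder's inequality, the open sets $U_k$ decrease, and $U_k\subset\{M(u^p)>T_k^p\}$. Let $N=\sum_k1_{U_k}$. The weak-type inequality for $M$ gives the bound for $\|N\|_1$. Note that $\zeta\in U_k$ exactly when $k<N(\zeta)$.

*Step 1: geometry of consecutive levels.* Fix $k$. Write $q=q_k$, $\tilde q=q_{k+1}$ and $A=\{u\ge2T_k\}$. The set $U_{k+1}$ is the union of the arcs $J$ with $\langle u^{\tilde q}\rangle_J>T_{k+1}^{\tilde q}$. For such an arc put
$$R_J=\langle u^q\rangle_J/T_k^q .$$
Then $R_J>16$ and $R_J|J|\le(\|u\|_q/T)^q\le1$. Every arc $I\supset J$ with $|I|<R_J|J|$ satisfies $\langle u^q\rangle_I>T_k^q$. Hence $R_JJ\subset U_k$.

Let $\theta=|A\cap J|/|J|$. Splitting $J$ along $A$ and applying Hölder's inequality gives
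$$16^{\tilde q}<\langle(u/T_k)^{\tilde q}\rangle_J\le2^{\tilde q}+\theta^{1-\tilde q/q}R_J^{\tilde q/q}.$$
The last term therefore exceeds $1$. It follows that
$$\theta\ge R_J^{-\tilde q/(q-\tilde q)}\ge R_J^{-\kappa_k},\qquad \kappa_k=2^{k+1}p'.$$

*Step 2: construction of $\psi$.* The function $\phi_k=(\phi-e^{-2T_k}\eta)_+$ vanishes on $A$. Almost everywhere off $U_k$ we have $u\le T_k$, and so $\phi_k\ge\phi/2$. Lemma 5, applied to $\phi_k$, gives $\psi_k$ with
$$0\le\psi_k\le\phi,\qquad \psi_k\ge\phi/2\text{ off }U_k,\qquad \psi_k=0\text{ on }U_{k+1},$$
$$D(\psi_k)^{1/2}\le C2^kp'\big(D(\phi)+D(\eta)\big)^{1/2}.$$
Define $\psi=\frac{15}{16}\sum_{k\ge0}16^{-k}\psi_k$. The triangle inequality gives the bound for $D(\psi)$. At a given point, the terms with $k<N-1$ vanish, while $\psi_N\ge\phi/2$. Thus
$$\tfrac13\,16^{-N}\phi\le\psi\le\min(1,16^{1-N})\,\phi. \tag{4}$$

*Step 3: $MN\le N+C$.* Let $N(\zeta)=k$ and $q=q_k$, and let $I\ni\zeta$ be an arc. Every arc containing $\zeta$ has $u^q$-mean at most $T_k^q$.

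Let $j>k$. Each point of $I\cap U_j$ lies in an arc $J$ with $\langle u^q\rangle_J>T_j^q\ge16T_k^q$. We must have $|J|\le|I|$, since otherwise $\langle u^q\rangle_{I\cup J}>8T_k^q$. So $J\subset3I$, and the weak-type inequality gives
$$|I\cap U_j|\le CT_j^{-q}\int_{3I}u^q\le C16^{k-j}|I|.$$
Summing over $j$ gives $\langle N\rangle_I\le k+C$.

*Step 4: the bound for $K(\psi)$.* Put $w=\log(\eta/\psi)$. By (4), $0\le w\le u+3N+2$. Since $\zeta\notin U_{N(\zeta)}$, we have $Mu\le16^NT$. With Step 3, this gives $Mw\le C16^NT$. By (4) again, $\psi\,Mw\le CT$. Lemma 3(a) now yields
$$(P\psi)^2P[\log\tfrac1\psi]\le(P\eta)^2P[\log\tfrac1\eta]+(P\psi)^2Pw\le K(\eta)+CT.\qquad∎$$

**Proof of Theorem C.** Apply Proposition 6 with $\eta=1$, and let $g=O(\psi^2)$. Then $|g|\le\phi$, and Lemma 1 bounds $D(g)$. Finally,
$$\log(1/g(0))\le2(\|u\|_1+3\|N\|_1+2)\le CT.\qquad∎$$

## 6. Proof of Theorem A

The central case is the following strengthening of (F1).

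**Theorem 7.** *Let $f,h\in\mathcal D$ be outer and bounded by $1$. If $h=0$ q.e. on $Z(f)$ and $\log^+|h/f|\in L^p$ for some $p>1$, then $h\in[f]$.*

*Proof.* We may assume $p<\infty$ and $h(0)>0$. Let $\eta=\eta_h$ and $\phi=\min(|f|,\eta)$. Since $\eta\le|h|$, the function $\eta$ vanishes q.e. on $\{\phi=0\}$, and $u=\log(\eta/\phi)\in L^p$.

Choose an open set $G_n$ of capacity less than $n^{-2}$ such that, on $\mathbb T\setminus G_n$, the functions $\phi$ and $\eta$ are continuous and $\phi>0$ wherever $\eta>0$. Then $\phi$ is bounded away from zero on the compact set $\{\eta\ge1/n\}\setminus G_n$. Choose $e_n\ge0$ with $e_n\ge1$ a.e. on $G_n$ and $\|e_n\|_2^2+D(e_n)<n^{-2}$. Put
$$\phi_n=\max(\phi,\ \eta-\tfrac1n-e_n).$$
Then
$$\phi\le\phi_n\le\min(\eta,C_n\phi),\qquad \sup_nD(\phi_n)<\infty,\qquad \phi_n\to\eta\text{ in measure}.$$
The functions $u_n=\log(\eta/\phi_n)$ satisfy $0\le u_n\le u$. So $\|u_n\|_p\to0$ by dominated convergence.

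Apply Proposition 6 to $\phi_n\le\eta$, with $T=1+\|u\|_p$. We obtain $\psi_n$ and $N_n$ such that $D(\psi_n)$ and $K(\psi_n)$ are bounded and $\|N_n\|_1\to0$. By Lemma 1 and (F1), the functions $g_n=O(\psi_n^2)$ form a bounded sequence in $[f]$. In $\mathbb D$,
$$|g_n|\ge\tfrac19|O(\eta^2)|\exp\big(-2P[u_n+3N_n]\big).$$
A weak cluster point $g\in[f]$ therefore satisfies $|g|\ge\frac19|O(\eta^2)|$. By (F1) and Lemma 2, $h\in[O(\eta^2)]\subset[f]$. ∎

To obtain the full statement of Theorem A we localize, by a variant of Korenblum's method (compare [EKR2]).

**Outer $f$.** Clearly $[f]\subset\mathcal D_{Z(f)}$. For the converse, by (F1) and (F2) we may assume $|f|\le1$, and it suffices to show that $h\in[f]$ for each outer $h\in\mathcal D_{Z(f)}$ with $|h|\le1$. Normalize $f(0),h(0)>0$, and let $\phi=\eta_f$ and $\eta=\eta_h$.

For each $1$-Lipschitz $\lambda:\mathbb T\to[0,1]$ put
$$\psi_\lambda=\min\big(\max(\phi,\lambda),\max(\phi,\eta)\big),\qquad g_\lambda=O(\psi_\lambda^2).$$
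By (2), (3) and Lemma 1, the $g_\lambda$ are uniformly bounded in $\mathcal D$. The set $\mathcal L=\{\lambda:g_\lambda\in[f]\}$ has the following properties.

* It contains $0$, because $[g_0]=[f]$.
* It is closed under maxima, by (F3).
* It is closed under uniform limits, by dominated convergence and weak closedness of $[f]$.
* If $\lambda\in\mathcal L$ and $\lambda'\le C\lambda$, then $\lambda'\in\mathcal L$, by (F1).

Being compact and closed under maxima, $\mathcal L$ has a largest element $\lambda_*$. Let $F=\{\lambda_*=0\}$. If $F$ is empty, then $1\in\mathcal L$. Since $\psi_1\ge\eta$, this gives $h\in[f]$.

Suppose that $F\ne\emptyset$, and let $d=\min(1,\operatorname{dist}(\cdot,F))$. Since $(d-\varepsilon)_+\le C_\varepsilon\lambda_*$ for every $\varepsilon>0$, we have $d\in\mathcal L$. We claim that for some open arc $I$ meeting $F$ and some $p>1$,
$$\log\max(\phi,d)\in L^p(I). \tag{5}$$
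If $F\not\subset\Sigma(f)$, this follows from the last assertion of Lemma 2. Otherwise, by Baire's theorem, a nonempty relatively open part of $F$ lies in a single strong Carleson set $E$. Near a point of that part we have $d\ge\operatorname{dist}(\cdot,E)$, which gives (5).

Let $\mu=\min(1,\operatorname{dist}(\cdot,\mathbb T\setminus I))$. Off $I$ we have $\psi_\mu=\phi\le\psi_d$. On $I$ we have $\psi_\mu/\psi_d\le1/\max(\phi,d)$. Thus $\log^+|g_\mu/g_d|\in L^p(\mathbb T)$.

Since $f\in[g_0]\subset[g_d]$, we have $Z(g_d)\subset Z(f)$ up to a polar set. Also $|g_\mu|\le\max(|f|,|h|)$ on $\mathbb T$, so $g_\mu=0$ q.e. on $Z(g_d)$. Theorem 7 gives $g_\mu\in[g_d]\subset[f]$. Hence $\mu\le\lambda_*$, which contradicts $I\cap F\ne\emptyset$. This proves that $[f]=\mathcal D_{Z(f)}$.

**General $f$.** Write $f=\Theta f_o$ with $f_o$ outer. The sets $Z(f)$ and $Z(f_o)$ agree up to a polar set, so (F3) gives $[f]=\Theta H^2\cap\mathcal D_{Z(f)}$.

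Finally, let $\mathcal M$ be a closed invariant subspace containing $f$. By (F3), $\mathcal M=\Theta'H^2\cap[G]$ with $G$ outer, and $f_o\in[G]$. So $G_1=G\vee f_o$ generates $[G]$. Since $\Sigma(G_1)\subset\Sigma(f)$, the outer case gives $[G]=\mathcal D_{Z(G_1)}$. ∎

## 7. Porous sets: proof of Theorem E(a)

Let $E=\underline Z(f)$. By (F1) we may assume $E\ne\emptyset$. Put $d=\operatorname{dist}(\cdot,E)/2\pi$. Porosity implies (see [EKM, §3])
$$\sup_I\ \langle\log^+(|I|/d)\rangle_I<\infty. \tag{6}$$

Let $\phi=\eta_{f\wedge1}$. Since $|f|$ is bounded below away from $E$, we have $\max(\phi,(d-\varepsilon)_+)\le C_\varepsilon|f|$. Using (3), Lemma 1 and (F1), and letting $\varepsilon\to0$, we get
$$O(\max(\phi,d)^2)\in[f]. \tag{7}$$

Put $\Gamma(\zeta)=(1-d(\zeta))\zeta$. For $0\le\chi\le1$, not a.e. zero, define $\psi=(P\chi)\circ\Gamma$. We claim that
$$D_\omega(\psi)\le CD_\omega(\chi),\qquad K(\psi)\le C_E. \tag{8}$$

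Fix $z=r\xi$ with $\xi\in\mathbb T$. Put $t=\max(1-r,d(\xi))$, $z^*=(1-t)\xi$ and $a=P\chi(z^*)$. Either $z^*=z$ and $d(\xi)\le1-r$, or $z^*=\Gamma(\xi)$. In both cases $|\Gamma(\zeta)-z^*|\le C|\zeta-z|$.

Write $P\chi=\operatorname{Re}F$ with $F\in H^2$. The radial maximal theorem, applied to $w\mapsto(F(w)-F(z^*))/(w-z^*)$, gives
$$P[(\psi-a)^2](z)\le C(1-r^2)\int_{\mathbb T}\frac{(\chi(\zeta)-a)^2}{|\zeta-z^*|^2}\,|d\zeta| .$$
Among all constants, $a$ minimizes the last integral. Also $|\zeta-z|\le2|\zeta-z^*|$. Hence the right side is at most $C\operatorname{Var}_z\chi$, which proves the first half of (8). The right side is also at most $C\operatorname{Var}_{z^*}\chi\le Ca$, so $(P\psi(z))^2\le Ca$.

By Harnack's inequality,
$$\log\frac1{\psi(\zeta)}\le C+\log\frac1a+\log\frac t{d(\zeta)}+2\log\Big(1+\frac{|\zeta-\xi|}t\Big).$$
The last term has bounded Poisson integral at $z$, because $t\ge1-r$. The means of $\log^+(t/d)$ over arcs $I$ centred at $\xi$ with $|I|\ge1-r$ are also bounded. Indeed, if $|I|\ge t$ this follows from (6). Otherwise $t=d(\xi)$ and $d\ge t/2$ on $I$. Thus $P[\log(1/\psi)](z)\le C_E+\log(1/a)$, and (8) follows.

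Apply this to $\chi_n=(1-|e_n|)_+$, where the $e_n$ come from $c_\omega(E)=0$. The resulting $\psi_n$ tend to $1$ off $E$. They satisfy $\psi_n\le C_nd$, because $\chi_n$ vanishes near $E$. By (7), (8) and (F1), $O(\psi_n^2)\in[f]$. As in the proof of Theorem D, these functions tend weakly to $1$. ∎

## 8. Counterexamples

Both examples use a backward induction through the generations of a Cantor set, an idea taken from [CFG, Ma].

Fix $0\le\alpha<1$, with $\mathcal D_0=\mathcal D$, and identify $\mathbb T$ with $\mathbb R/\mathbb Z$. For an infinite set $S\subset\mathbb N$, let $\tau(j)=\#(S\cap[1,j])$. Let $Q_j$ be the union of the closed dyadic arcs of length $2^{-j}$ whose binary digits in the positions $S\cap[1,j]$ are zero. There are $N_j=2^{j-\tau(j)}$ such arcs. Put
$$E=\bigcap_jQ_j,\qquad d=\frac{\operatorname{dist}(\cdot,E)}{2\pi},\qquad X_j=\{\zeta\in\mathbb T:d(\zeta)\le2^{-j}\},\qquad r_j=\frac{2^{\alpha j}}{N_j}.$$
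The set $X_j$ contains $Q_j$ and lies in the fivefold dilates of its arcs. Hence $|X_j|\asymp2^{-\tau(j)}$, and
$$\int_0\frac{dt}{t^\alpha|E_t|}=\infty\iff\sum_jr_j=\infty. \tag{9}$$

**Lemma 8.** *Let $f\in\mathcal D_\alpha$. Suppose there are integers $t_{k-1}<n_k\le t_k$ and numbers $V_k\to\infty$ such that*

*(i) $R_k:=r_{n_k}+\sum_{j\in S\cap(t_{k-1},n_k]}r_j=o(e^{-2V_{k-1}})$;*

*(ii) $\theta_kV_k/V_{k-1}\to\infty$, where $\theta_k=2^{\tau(n_k)-\tau(t_k)}$;*

*(iii) $\langle|f|\rangle_{Q_{t_k}}=o(e^{-V_k})$.*

*Then $f$ is not cyclic in $\mathcal D_\alpha$.*

*Proof.* Let $g$ be outer, with $|g|\le1$ and $D_\alpha(g)\le B^2$. Put $a_j=\langle|g|\rangle_{Q_j}$. Recall that
$$D_\alpha(g)\asymp\sum_n n^{1-\alpha}|\hat g(n)|^2\asymp\iint\frac{|g(\zeta)-g(\xi)|^2}{|\zeta-\xi|^{2-\alpha}}\,|d\zeta|\,|d\xi| .$$

If $j\notin S$, then $a_j=a_{j-1}$. If $j\in S$, pair each arc $I$ of $Q_j$ with its dyadic sibling $I'$. The Cauchy–Schwarz inequality gives
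$$|a_j-a_{j-1}|^2\le Cr_j\sum_I\iint_{I\times I'}\frac{|g(\zeta)-g(\xi)|^2}{|\zeta-\xi|^{2-\alpha}}\,|d\zeta|\,|d\xi|.$$
The squares $I\times I'$, over all generations, have disjoint interiors. Hence $a_{t_{k-1}}\le a_{n_k}+CBR_k^{1/2}$.

Now let $n=n_k$ and $\tilde g(\zeta)=g((1-2^{-n})\zeta)$. From the Fourier series, $\|g-\tilde g\|_2^2\le CB^22^{-(1-\alpha)n}$. Thus $\langle|g-\tilde g|\rangle_{Q_n}\le CBr_n^{1/2}$.

Let $\zeta$ lie in an arc $I$ of $Q_n$. The Poisson kernel at $(1-2^{-n})\zeta$ is at least $c/|I|$ on $I$, for an absolute $c\in(0,1)$. Since $\log|g|\le0$, Jensen's inequality gives
$$\log|\tilde g(\zeta)|\le c\theta_k\langle\log|g|\rangle_{I\cap Q_{t_k}}\le c\theta_k\log\langle|g|\rangle_{I\cap Q_{t_k}}.$$
By concavity, $\langle|\tilde g|\rangle_{Q_n}\le a_{t_k}^{c\theta_k}$. Altogether,
$$a_{t_{k-1}}\le a_{t_k}^{c\theta_k}+CBR_k^{1/2}.$$

By (i) and (ii), there is $k_0$, depending on $B$ but not on $g$, such that $V_{k_0}>0$ and, for $k>k_0$,
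$$a_{t_k}\le e^{-V_k}\ \Longrightarrow\ a_{t_{k-1}}\le e^{-V_{k-1}}.$$
If $|g|\le C_g|f|$, then (iii) gives the premise for all large $k$. Hence $a_{t_{k_0}}\le e^{-V_{k_0}}<1$, whatever the value of $C_g$. The functions $h_n$ in (1) tend to $1$ in $L^2$, so they cannot exist. ∎

In both examples $f=O(\psi^2)$, where $\psi$ is continuous, vanishes exactly on $E$, and is locally Lipschitz off $E$. Such an $f$ extends continuously and without zeros to $\mathbb T\setminus E$. Also $|f|\le P[\psi^2]\to0$ at points of $E$. So $f$ is continuous on $\overline{\mathbb D}$ with zero set $E$.

### Proof of Theorem E(b)

Let $t_1=2$ and $t_k=2^{t_{k-1}}$. Define
$$\sigma(x)=\max\Big\{\gamma x,\ \max_k\min\big((1-\alpha)t_k,\ x-\alpha t_k\big)\Big\}.$$
This function is nondecreasing and $1$-Lipschitz, and $\sigma(0)=0$. So $\tau(j)=\lfloor\sigma(j)\rfloor$ defines a set $S$. We have $|E_t|=O(t^\gamma)$. Also $r_{t_k}\ge1/2$, so the integral in (9) diverges.

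Let $f=O(d^2)$. Then $1/f\in H^s$ for $s<\gamma/2$. Lemmas 3(b) and 1 show that $f\in\mathcal D$.

Put $n_k=t_k-t_{k-1}/2$. On $[t_{k-1},t_k]$,
$$\sigma(x)=\max\{\gamma x,\ (1-\alpha)t_{k-1},\ x-\alpha t_k\}.$$
If $j\in S\cap(t_{k-1},t_k]$, then $\sigma(j)>\sigma(j-1)$, so the constant term is not the maximum at $j$. The same is true at $j=n_k$ when $k$ is large. For these $j$,
$$r_j\le2^{-(1-\alpha-\gamma)j}+2^{-\alpha(t_k-j)}.$$
Hence $R_k\le C2^{-\beta t_{k-1}}$, where $\beta=\min(1-\alpha-\gamma,\alpha/2)$.

Take $V_k=\beta t_k/4$. Then (i) holds. Condition (ii) holds because $\theta_kV_k/V_{k-1}\ge2^{t_{k-1}/2}/t_{k-1}$. Condition (iii) holds because $|f|\le4^{-t_k}$ on $Q_{t_k}$. By Lemma 8, $f$ is not cyclic. ∎

### Proof of Theorem B

Theorem A shows that statement 2 implies statement 1. Suppose that statement 2 fails. We construct a counterexample to statement 1, with $\alpha=0$.

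*The set.* Start with $t_0=0$ and $V_0=1$. At stage $k$, put $\varepsilon=e^{-3V_{k-1}}$ and $\delta=e^{-2V_{k-1}}$. There are arbitrarily large $V_k$ with
$$\Psi(4V_k)\le V_k^{1+\varepsilon/2}.$$
For such a $V_k$, write $b=\lceil\log_2V_k\rceil$, $\ell=\lceil\varepsilon b\rceil$ and $L=b+3\ell$. All these quantities depend on $k$. Take $V_k$ so large that
$$V_k\ge\max(k,3b),\qquad b\ge\max(1/\varepsilon,2N_{t_{k-1}}),\qquad 2^{\ell/2}\ge2^kb .$$
In particular $b\ge2V_{k-1}$ and $\ell\le b$.

Omit the integers after $t_{k-1}$ from $S$, up to and including the first $s$ with $N_s>L/2$. Put the next $L$ integers into $S$, and set $t_k=s+L$ and $n_k=s+4\ell$.

On $(s,t_k]$ we have $1/L\le r_j<2/L$. So $\sum r_j=\infty$, and $E$ is polar by (9). Moreover, $R_k\le C\varepsilon$ and $\theta_kV_k=2^{\ell-b}V_k\ge2^{\ell-1}$. Thus (i) and (ii) hold.

*The function.* Define a nonincreasing sequence $w_j$ as follows at stage $k$:

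* $w_j=\delta$ for $t_{k-1}\le j\le s+\ell$;
* $w_{s+\ell+i}=\delta\,(1-\frac i{\ell+1})$ for $0\le i\le\ell$;
* $w_j=w_{j-1}/2$ for $s+2\ell<j<t_k$;
* $w_{t_k}=e^{-2V_k}$.

Let $W$ be the piecewise linear function with $W(2^{-j})=w_j$ and $W(0)=0$. Put $\psi=W(d)$, $v=\log(1/\psi)$ and $f=O(\psi^2)$. The integrability of $v$ follows from the estimates below. On $Q_{t_k}$ we have $\psi^2\le e^{-4V_k}$, so (iii) holds. It remains to show that $D(\psi)$ and $K(\psi)$ are finite, so that $f\in\mathcal D$ by Lemma 1, and that $\Psi(2v)\in L^1$.

*Energy.* Extend $\psi$ to $\mathbb D$ by the same formula $W(d)$. On $\{2^{-j}<d\le2^{1-j}\}$, a set of area at most $CN_j4^{-j}$, its gradient is at most $C2^j(w_{j-1}-w_j)$. Therefore
$$D(\psi)\le C\sum_jN_j(w_{j-1}-w_j)^2 .$$
Stage $k$ contributes at most $L\delta^2/(\ell+1)\le4e^{-V_{k-1}}$ to this sum. So $D(\psi)<\infty$.

*The bound for $K(\psi)$.* Put $\Delta_j=\log(w_{j-1}/w_j)$. Then $\Delta_j=0$ for $j\notin S$, and $\Delta_{t_k}\le2V_k$. For all other $j$ we have $\Delta_j\le\log2$.

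Let $\zeta\in X_i\setminus X_{i+1}$, so that $\psi(\zeta)\le w_i$. Everywhere off $E$,
$$v\le\log(1/w_i)+\sum_{j>i}\Delta_j1_{X_{j-1}}.$$
For $j>i$ we have $M1_{X_{j-1}}(\zeta)\le C2^{\tau(i)-\tau(j)}$. This is trivial if $j\le i+2$. Otherwise, an arc joining $\zeta$ to $X_{j-1}$ has length at least $2^{-i-2}$, and $X_{j-1}$ occupies a fraction at most $C2^{\tau(i)-\tau(j)}$ of each dyadic arc of length $2^{-i}$. Consequently
$$\psi(\zeta)Mv(\zeta)\le1+C\sum_{j>i}\Delta_j\,w_i\,2^{\tau(i)-\tau(j)}.$$

The terms with $j\notin\{t_k\}$ sum to at most $1$. For $i<t_k$ we have $w_i2^{\tau(i)-\tau(t_k)}\le2^{-b-\ell}$, with the parameters of stage $k$. This is clear for $i\le s+2\ell$, and $w_i2^{\tau(i)}$ is constant for $s+2\ell\le i<t_k$. So the term $j=t_k$ is at most $2^{1-\ell}\le2^{1-k}$. Thus $\psi\,Mv$ is bounded. In particular $v\in L^1$, and $K(\psi)<\infty$ by Lemma 3(a).

*The Orlicz condition.* By convexity, $\Psi(t)\le2^{\ell/2}t$ for $t\le4V_k$. The set $Y_k=\{2V_{k-1}<v\le2V_k\}$ lies in $X_{s+\ell}$, which has measure at most $C2^{-\ell}$. Outside $X_{t_k-1}$, which has measure at most $C2^{-L}$, we have $v\le2V_{k-1}+L\le5b$. Therefore
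$$\int_{Y_k}\Psi(2v)\le C2^{\ell/2}\big(b\,2^{-\ell}+V_k2^{-L}\big)\le Cb\,2^{-\ell/2}\le C2^{-k}.$$
So $f$ satisfies the hypotheses of statement 1. By Lemma 8, it is not cyclic. ∎
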